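# The number of sign changes of S(t) and a Berry–Esseen bound in Selberg's central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S(t)=\frac1\pi\arg\zeta(\frac12+it)$ changes sign $\asymp T\log T/\sqrt{\log\log T}$ times on $[0,T]$. We deduce this from a multivariate form of Selberg's central limit theorem with error $O(1/\sqrt{\log\log T})$, which removes the triple logarithms from the error terms of Selberg and Tsang. All results are unconditional.

## 1. Introduction

Let $L(t)=\log\zeta(\frac12+it)$, defined by continuous variation from $+\infty+it$. Let $S=\frac1\pi\operatorname{Im}L$, made right-continuous at ordinates of zeros. We write $\log_k$ for the $k$-fold logarithm. Throughout, $\varepsilon\in(0,\frac12)$ is fixed, $T$ is large, and
$$T^{1/2+\varepsilon}\le H\le T,\qquad \mathcal L=\log T,\qquad V=\tfrac12\log_2T .$$
The symbols $\mathbb P_T$ and $\mathbb E_T$ refer to $t$ chosen uniformly in $[T,T+H]$.

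### Previous results

Let $Z(T)$ be the number of sign changes of $S$ on $[0,T]$. Selberg [Se1] proved $Z(T)\ge T(\log T)^{1/3-o(1)}$ in 1946, and Ghosh [Gh] proved $Z(T)\ge T(\log T)^{1-o(1)}$. The best bounds I know of are in Tsang's thesis [Ts] (see [Go, §10]):
$$T\log T\,e^{-c(\log_3T)^2}\ll Z(T)\ll T\log T\,\frac{\log_3T}{\sqrt{\log_2T}}.$$
One expects $Z(T)\sim T\log T/\sqrt{\pi\log_2T}$, but even the order of magnitude has been open.

In Selberg's central limit theorem, the best known error in Kolmogorov distance is $O((\log_3T)^2/\sqrt{\log_2T})$ for $\operatorname{Re}L$ and $O(\log_3T/\sqrt{\log_2T})$ for $\operatorname{Im}L$ [Ts, Se2]. The second bound is also known in shorter intervals than ours [IK]. Radziwiłł and Soundararajan [RS2, §7] report that their method gives nothing stronger, and Hsu and Wong [HW] recently singled out the removal of the triple logarithms as a challenge. On the Riemann hypothesis, Roberts obtained $O(\sqrt{\log_4T/\log_2T})$ in Dudley distance (see [HW, §1.1]).

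### New results

Let $Z_a$ be the number of sign changes of $S-a$ on $[T,T+H]$. Let $\gamma_1\le\gamma_2\le\cdots$ be the positive ordinates of the zeros. Let $t_m$ be the Gram points, defined by $\vartheta(t_m)=(m-1)\pi$ with $\vartheta$ the Riemann–Siegel function.

**Theorem 1.**

(i) We have $Z_a\ll H\mathcal L/\sqrt V$ for all real $a$. For fixed $A$ and $|a|\le A\sqrt V$, we have $Z_a\gg_A H\mathcal L/\sqrt V$. In particular
$$Z(T)\asymp\frac{T\log T}{\sqrt{\log\log T}}.$$

(ii) For $1\le B\le V^{1/3}$,
$$\frac1{2B}\int_{-B}^BZ_a\,da=\frac{H\log T}{\sqrt{\pi\log\log T}}\Big(1+O\Big(\frac1B\Big)\Big).$$

(iii) The number of $m$ with $T<\gamma_m\le T+H$ and $t_{m-1}<\gamma_m\le t_m$ is $\asymp H\mathcal L/\sqrt V$.

Part (iii) determines how often Gram's law holds in Selberg's sense (see [Ko]). Part (ii) gives the expected constant after an arbitrarily slowly growing average over the level. The asymptotic at the single level $a=0$ is not proved here.

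Let $\xi_p$ be independent standard complex Gaussians, with $\mathbb E|\xi_p|^2=1$, and put $\mathcal G(h)=\sum_{p\le T}\xi_pp^{-1/2-ih}$. Given $h_1,\dots,h_d\in[-1,1]$ and real $\phi_1,\dots,\phi_d$, put
$$Y=\big(\operatorname{Re}e^{-i\phi_k}L(t+h_k)\big)_{k\le d},\qquad G=\big(\operatorname{Re}e^{-i\phi_k}\mathcal G(h_k)\big)_{k\le d}.$$

**Theorem 2.** The following hold with constants depending only on $\varepsilon$ and $d$.

(i) For all $x\in\mathbb R^d$,
$$\mathbb P_T(Y_k\le x_k\text{ for all }k)=\mathbb P(G_k\le x_k\text{ for all }k)+O(V^{-1/2}).$$

(ii) If the boundary of a Borel set $R\subset\mathbb C$ is covered by $N\ge1$ unit discs, then
$$\mathbb P_T(L(t)\in R)=\mathbb P(\mathcal G(0)\in R)+O(N/V).$$

(iii) If $\Phi:\mathbb R^d\to\mathbb R$ is $1$-Lipschitz, then $\mathbb E_T\Phi(Y)=\mathbb E\Phi(G)+O(1)$.

Each $G_k$ has variance $V+O(1)$. Hence $\log|\zeta(\frac12+it)|/\sqrt V$ and $\pi S(t)/\sqrt V$ are standard normal up to $O(1/\sqrt{\log\log T})$ in the Kolmogorov, Wasserstein and Dudley distances. For $d\ge2$ the error in (i) is best possible (§7).

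For a fixed disc $R$ of radius $r\ge1$ and large $T$, part (ii) gives $V\,\mathbb P_T(L\in R)=r^2/2+O(r)$. The local limit conjecture of [DKN] predicts the limit $r^2/2$. We thus obtain the conjectured order of magnitude for all sufficiently large discs, and the upper bound for all bounded sets.

### Method

Rodgers [Ro] proves a central limit theorem for rough statistics of the zeros by replacing the test function with a band-limited one. He bounds the difference by positive band-limited majorants whose averages can be computed. This costs only $O(1)$ against a diverging standard deviation.

We apply this principle to functions of the *value* of a prime sum $U$. We majorize the event $U=a+O(1)$ by a short Dirichlet polynomial, losing only a bounded factor. This lets us prove that Selberg's approximation $L=(\text{prime sum})+O(1)$ survives conditioning on that rare event (Proposition 6). Without the conditioning, one must allow errors as large as $\log_3T$ to make the exceptional set small enough.

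Band-limited approximations to the sign function already appear in [Ts]. Our blocks of primes come from the Brun–Hooley sieve [FH] and from [Ha, RS1]. Localizing prime sums inside twisted moments appears in [ABR], and our use of a mollifier follows [RS2].

## 2. Set-up

Let $\omega_p$ be independent and uniform on the unit circle, and independent of the $\xi_p$. Extend $\omega$ multiplicatively to the positive rationals. The symbols $\mathbb E$ and $\|\cdot\|_q$ refer to this model. A function of finitely many $\omega_p$ is also regarded as a function of $t$, through $\omega_p=p^{-it}$.

A trigonometric polynomial $B=\sum\hat B(k/l)\omega(k/l)$ has *length* at most $N$ if only $k,l\le N$ occur. It is *short* if its length is at most $T^\kappa$, where $\kappa=\varepsilon/100$.

**Blocks.** Put
$$\lambda_j=e^j/\mathcal L,\qquad I_j=\{p:\ 1/\lambda_{j+1}<\log p\le1/\lambda_j\},\qquad K_j=2j^2 .$$
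Then $\sum_{p\in I_j}1/p$ is bounded by an absolute constant. Fix $j_0\ge2$ with $20\sum_{j\ge j_0}j^2e^{-j}\le\kappa$. Twice below we also require $j_0$ to exceed an absolute constant.

The index $j$ runs over $j_0\le j\le J$, where $2\in I_J$. These blocks partition the primes up to $X=T^{e^{-j_0}}$, and larger $j$ means smaller primes. A polynomial in the $\omega_p,\bar\omega_p$ ($p\le X$) of degree at most $10K_j$ in each block $I_j$ is short.

A *block sum of size $c$* is a sum $Q=\sum_{p\in I_j}c_p\omega_p/\sqrt p$ with $|c_p|\le c$, or the same with $\omega_p^2$ in place of $\omega_p$. Hoeffding's inequality gives
$$\|Q\|_q\ll c\sqrt q\quad\text{uniformly in }q\ge1,\qquad \mathbb Ee^{A|Q|}\ll_{A,c}1. \tag{2.1}$$

**A kernel.** Fix $\psi\ge0$ with $\int\psi=1$ and $\psi(x)=\int\chi(u)e^{iux}du$, where $\chi$ is smooth and supported in $[-\frac12,\frac12]$. Six integrations by parts give $\psi^{(k)}(x)\ll(1+|x|)^{-6}$ uniformly in $k\ge0$. So $\psi_d=\psi^{\otimes d}$ satisfies
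$$\int_{\mathbb R^d}|\partial^\beta\psi_d(x)|(1+|x|)^4dx\ll1\quad\text{uniformly in }\beta. \tag{2.2}$$

For $n\in\{0,1,2\}$ put $w(x)=(1+|x|)^{-4}$ on $\mathbb R^n$. Then $w(x+y)\le w(x)(1+|y|)^4$. For $n\ge1$, the function $g=\psi_n*\sqrt w$ satisfies
$$g\asymp\sqrt w,\qquad |\partial^\beta g|\ll\sqrt w\quad\text{for all }\beta, \tag{2.3}$$
with absolute constants.

**Conditioned measures.** Call $U=\sum_jU_j\in\mathbb R^n$ *admissible* if, for some $|c_p|=1$, one of the following holds:

- $n=2$ and $U_j=\sum_{p\in I_j}c_p\omega_p/\sqrt p\in\mathbb C=\mathbb R^2$;
- $n=1$ and $U_j$ is the real part of that sum;
- $n=0$ and $U=0$.

For admissible $U$ and $a\in\mathbb R^n$, define
$$d\mu=V^{n/2}w(U-a)\,d\mathbb P_T,\qquad d\nu=V^{n/2}w(U-a)\,d\mathbb P .$$
**All estimates below are uniform in $U$ and $a$.**

**Lemma 1.** Let $q\ge1$ be fixed.

(a) Obtain $R$ from $U$ by deleting some primes and replacing some $\omega_p$ by $\xi_p$. Let $v=\frac12\sum1/p$ over the remaining primes. Then $\sup_b\mathbb Ew(R-b)\ll(1+v)^{-n/2}$.

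(b) If $\Psi$ depends only on $m$ blocks and on primes $p>X$, then $\|\Psi\|_{L^q(\nu)}\ll(1+m)\|\Psi\|_q$.

(c) Let $\eta_j\ge0$ depend only on block $j$, with $\sum_j\|\eta_j\|_q\ll1$. Let $\Psi$ depend only on primes $p>e^{1/\lambda_\ell}$. Then
$$\Big\|\Psi\Big(\prod_{j\ge\ell}(1+\eta_j)-1\Big)\Big\|_{L^q(\nu)}\ll\|\Psi\|_q\sum_{j\ge\ell}j\|\eta_j\|_q .$$

*Proof.* (a) We may assume $n\ge1$. We have $w\ll g^2$, and $g^2$ has a bounded Fourier transform supported in $[-1,1]^n$. On that cube $|\mathbb Ee^{iu\cdot R}|\le e^{-v|u|^2/2}$, because the Bessel function satisfies $0\le J_0(x)\le e^{-x^2/4}$ for $|x|\le1$. Apply Fourier inversion.

(b) Condition on the variables in $\Psi$ and apply (a) to the other blocks. They have $V\le v+O(1+m)$, so $V^{n/2}(1+v)^{-n/2}\ll1+m$.

(c) Write the function as $\sum_{j\ge\ell}\Psi\eta_j\prod_{\ell\le i<j}(1+\eta_i)$. Apply (b) and independence to each term. ∎

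## 3. Mean values

For $\operatorname{Re}s>\frac12$ let $\zeta_\omega(s)=\sum_m\omega(m)m^{-s}$, which converges in $L^2$.

**Lemma 2.** (a) If $B$ has length at most $T^{2\kappa}$, then $\mathbb E_TB=\mathbb EB+O(T^{-\kappa}\mathbb E|B|)$.

(b) Let $W\ge0$ be short, and let $M(s)=\sum_{m\le T^\kappa}b_m\omega(m)m^{-s}$ with $|b_m|\le1$. Let $c\in\{0,1\}$ and $s=\sigma+iy$, with $\frac12<\sigma\le3$ and $|y|\le1$. Then
$$\mathbb E_T\big[|\zeta(s+it)M(s)-c|^2W\big]\le\mathbb E\big[|\zeta_\omega(s)M(s)-c|^2W\big]+O(T^{-\kappa}\mathbb EW).$$

*Proof.* (a) There are at most $T^{4\kappa}$ frequencies, each coefficient is at most $\mathbb E|B|$ in modulus, and $|\log(k/l)|\ge T^{-2\kappa}$ for $k\ne l$.

(b) We have $|\zeta|^2\ll T^{1/2}$, $|M|^2\ll T^\kappa$ and $W\le T^{2\kappa}\mathbb EW$. So moving the endpoints of $[T,T+H]$ by $y$ has a negligible effect. After rotating $\omega$, we may therefore take $y=0$.

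We use the following twisted moment [RS2, Lemma 4], which goes back to Selberg. For coprime $k,l\le x$, uniformly in $\frac12<\sigma\le1$,
$$\int_x^{2x}\Big(\frac kl\Big)^{it}|\zeta(\sigma+it)|^2dt=\int_x^{2x}\Big(\frac{\zeta(2\sigma)}{(kl)^\sigma}+\Big(\frac t{2\pi}\Big)^{1-2\sigma}\frac{\zeta(2-2\sigma)}{(kl)^{1-\sigma}}\Big)dt+O\big(x^{1-\sigma+\kappa}\min(k,l)\big).$$
Sum this dyadically downwards from $T+H$ and from $T$, stopping in $[T^{1/4},2T^{1/4}]$, and subtract. The leftover range contributes $O(T^{1/2})$ to each side, since the poles cancel and the integrand on the right is $O(\mathcal L)$. For coprime $k,l\le T^{2\kappa}$ and $\sigma<1$, this gives
$$\mathbb E_T\big[|\zeta(\sigma+it)|^2\omega(k/l)\big]=\zeta(2\sigma)(kl)^{-\sigma}-C_\sigma(kl)^{\sigma-1}+O(T^{1/2+5\kappa}/H). \tag{3.1}$$
Here $C_\sigma$ is independent of $k,l$, and $C_\sigma\ge0$ because $\zeta(2-2\sigma)<0$.

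We also have $\zeta(\sigma+it)=\sum_{m\le T}m^{-\sigma-it}+O(T^{-\sigma})$ [Ti, Theorem 4.11]. For $1\le\sigma\le3$, termwise integration gives (3.1) with $C_\sigma=0$, the off-diagonal terms contributing $O(kl\mathcal L^2/H)$. For all $\frac12<\sigma\le3$, it also gives
$$\mathbb E_T[\zeta(\sigma+it)\omega(k/l)]=\mathbb E[\zeta_\omega(\sigma)\omega(k/l)]+O(T^{1/2+2\kappa}/H). \tag{3.2}$$

Expand the square. Apply (3.1) to $B=|M|^2W$, apply (3.2) to $MW$, and apply (a) to $W$. There are $O(T^{4\kappa})$ coefficients, each $O(T^\kappa\mathbb EW)$, so the errors are acceptable.

The first term of (3.1) equals $\mathbb E[|\zeta_\omega(\sigma)|^2\omega(k/l)]$. For $\sigma<1$, the numbers $(kl)^{\sigma-1}$ are the Fourier coefficients of the product of the Poisson kernels of radii $p^{\sigma-1}$. Since $B\ge0$, we get $\sum\hat B(k/l)(kl)^{\sigma-1}\ge0$. So the second term of (3.1) contributes at most $0$. ∎

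## 4. A polynomial majorant

**Lemma 3.** Let $\varpi>0$ on $\mathbb R^d$ satisfy $\varpi(x+y)\le\varpi(x)(1+|y|)^4$. Let $f$ be real and smooth, with $|\partial^\beta f|\le\varpi$ for all $\beta\neq0$. For $j_0\le\ell\le J+1$, there is a real polynomial $A$ in $y_\ell,\dots,y_J\in\mathbb R^d$, of degree less than $K_j$ in $y_j$, such that with $x=\sum_{j\ge\ell}y_j$,
$$|A-f(x)|\le\varpi(x)\Big(\prod_{j\ge\ell}(1+\eta_j)-1\Big),\qquad \eta_j=\frac{8(1+|y_j|^4)(d|y_j|^2)^{K_j/2}}{K_j!}.$$

*Proof.* Let $E_j=\sum_{k<K_j}(y_j\cdot\nabla)^k/k!$ and $A=\big((\prod_jE_j)f\big)(0)$. Taylor's formula says that $(E_jf)(z-y_j)=f(z)-R_jf(z)$, where
$$R_jf(z)=\frac1{(K_j-1)!}\int_0^1u^{K_j-1}(y_j\cdot\nabla)^{K_j}f(z-uy_j)\,du .$$
These operators commute with each other and with translations, so $A=\big(\prod_j(1-R_j)f\big)(x)$. Expand the product. A nonempty set $\mathcal S$ of indices contributes at most $\varpi(x)\prod_{j\in\mathcal S}\eta_j$ in modulus. ∎

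Since $z^K/K!\le e^{-K+ez}$ for $z\ge0$, we have, with an absolute constant,
$$\eta_j\ll e^{-K_j+3\sqrt d\,|y_j|}. \tag{4.1}$$
Suppose each coordinate of $y_j$ is the real part of a block sum of size $1$ on $I_j$. Then (2.1) and Lemma 1(c) show that
$$\Theta=\prod_{j\ge j_0}(1+\eta_j)\ \text{ is short and }\ \|\Theta\|_{L^q(\nu)}\ll_q1. \tag{4.2}$$

**Lemma 4.** There are a short $W$ and a function $\Psi$ with $\|\Psi\|_{L^2(\nu)}\ll1$ such that, for every $\omega$,
$$w(U-a)\le W\le w(U-a)\Psi .$$

*Proof.* If $n=0$, take $W=\Psi=1$. Otherwise put $x_\ell=\sum_{j\ge\ell}U_j-a$ and $s_j=\sum_{i\le j}U_i$, so that $U-a=s_j+x_{j+1}$. Let $A_\ell$ be the polynomial of Lemma 3 for $f=g(\cdot-a)$, $\varpi=C\sqrt{w(\cdot-a)}$ and $y_j=U_j$.

By (2.3), we always have $A_\ell^2\ll w(x_\ell)\Theta^2$. If $|U_j|\le K_j/10$ for all $j\ge\ell$, then (4.1) gives $\eta_j\ll e^{-K_j/2}$ for these $j$. Since $j_0$ is large, in that case $A_\ell^2\gg w(x_\ell)$.

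With a large constant $C'$, define the short polynomial
$$W=C'\Big(A_{j_0}^2+\sum_j\Big(\frac{10|U_j|}{K_j}\Big)^{2K_j}(1+|s_j|^4)A_{j+1}^2\Big).$$
If $|U_j|\le K_j/10$ for all $j$, the first term gives $W\ge w(U-a)$. Otherwise, let $j$ be the largest index with $|U_j|>K_j/10$. The $j$th term then gives the same bound, because $w(U-a)\le8(1+|s_j|^4)w(x_{j+1})$.

Likewise $w(x_{j+1})\le8(1+|s_j|^4)w(U-a)$. So the upper bound holds with
$$\Psi=C''\Theta^2\Big(1+\sum_j\Big(\frac{10|U_j|}{K_j}\Big)^{2K_j}(1+|s_j|^4)^2\Big).$$
The $j$th summand depends on at most $j$ blocks. By Lemma 1(b), Cauchy–Schwarz and (2.1), its $L^4(\nu)$ norm is $\ll j^9(C/K_j)^{K_j}$, which is summable. Now use (4.2) with $q=8$. ∎

**Corollary 5.** (a) If $B\ge0$ is short, then $\int B\,d\mu\ll\|B\|_{L^2(\nu)}$. In particular $\mu$ has bounded mass.

(b) A block sum $Q$ of size $c$ on $I_j$ satisfies $\|Q\|_{L^q(\mu)}\ll c\sqrt q$, uniformly for even $q\le2K_j$.

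(c) For $M,s,c$ as in Lemma 2(b),
$$\|\zeta(s+it)M(s)-c\|_{L^2(\mu)}\ll\|\zeta_\omega(s)M(s)-c\|_{L^4(\nu)}+T^{-\kappa/2}.$$

*Proof.* By Lemmas 4 and 2(a),
$$\int B\,d\mu\le V^{n/2}\mathbb E_T[BW]\ll V^{n/2}\mathbb E[BW]\le\int B\Psi\,d\nu\ll\|B\|_{L^2(\nu)}.$$
For (b), take $B=|Q|^q$ and use Lemma 1(b) and (2.1). For (c), argue as in (a), using Lemma 2(b) and $V^{n/2}\mathbb EW\ll1$. ∎

## 5. Selberg's approximation under conditioning

Put $P(t)=\sum_{p\le X}p^{-1/2-it}$ and $\mathcal E=L-P$.

**Proposition 6.** Uniformly for $|h|\le1$, we have $\int|\mathcal E(t+h)|^4d\mu\ll1$.

Write $s=\frac12+\delta+iy$ and $P_j(s)=\sum_{p\in I_j}\omega_pp^{-s}$. In Steps 1–3, $\ell$ is an integer with $j_0\le\ell\le\ell_1:=\lfloor\frac14\log\mathcal L\rfloor$, and
$$\alpha=e^{2\ell}/\mathcal L=e^\ell\lambda_\ell\le\mathcal L^{-1/2}.$$

### Step 1. The mollifier

Let $F_j(s)=\prod_{p\in I_j}(1-\omega_pp^{-s})$, and let $M_j(s)$ consist of its terms of degree at most $K_j$. Put $F=\prod_{j\ge\ell}F_j$ and $M=\prod_{j\ge\ell}M_j$. Then $M$ has the form required in Lemma 2(b).

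Let $\delta\ge0$ and $2\le r\le2e^{\delta/\lambda_{j+1}}$, so that $rp^{-\delta}\le2$ on $I_j$. From $|1-z|\le\exp(-\operatorname{Re}z+|z|^2/2)$ we get
$$\max_{|z|=r}\prod_{p\in I_j}|1-z\omega_pp^{-s}|\ll e^{r|P_j(s)|}.$$
Also $|F_j(s)|^{-1}\ll e^{|P_j(s)|}$. Cauchy's estimate for the coefficients in $z$ gives, with an absolute constant,
$$\theta_j:=|M_j(s)/F_j(s)-1|\ll r^{-K_j}e^{2r|P_j(s)|}.$$
Take $r=2$. Since $e^{0.4}<2$ and $j_0$ is large,
$$|P_j(s)|\le K_j/10\ \text{ for all }j\ge\ell\quad\Longrightarrow\quad|M(s)/F(s)-1|\le\tfrac14. \tag{5.1}$$
Take instead the largest allowed $r$. Then $rP_j(s)$ is a block sum of size $2$, so $\|\theta_j\|_4\ll2^{-K_j}e^{-\delta/\lambda_j}$.

For $\delta>0$, the function $\zeta_*=\zeta_\omega F$ is the sum of $\omega(m)m^{-s}$ over integers $m$ whose prime factors all exceed $e^{1/\lambda_\ell}$. Let $\tau$ be the divisor function. Cauchy–Schwarz on the coefficients of the square gives the general bound $\|\sum b_m\omega(m)\|_4^2\le\sum\tau(m)|b_m|^2$.

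The sum of $p^{-1-2\delta}$ over $p>e^{1/\lambda_\ell}$ is at most $\log(1+\lambda_\ell/\delta)+O(1)$. It is $O(e^{-2\delta/\lambda_\ell})$ when $\lambda_\ell\le\delta\le\frac52$. Hence $\|\zeta_*\|_4\ll1+\lambda_\ell/\delta$, and $\|\zeta_*-1\|_4\ll e^{-\delta/\lambda_\ell}$ in the latter range.

Write $\zeta_\omega M=\zeta_*+\zeta_*(M/F-1)$ and note that $|M/F-1|\le\prod_{j\ge\ell}(1+\theta_j)-1$. Lemma 1(b), Lemma 1(c) and Corollary 5(c) give, for $|y|\le1$,
$$\|\zeta(s+it)M(s)\|_{L^2(\mu)}\ll\ell(1+\lambda_\ell/\delta)\qquad(0<\delta\le\tfrac52), \tag{5.2}$$
$$\|\zeta(s+it)M(s)-1\|_{L^2(\mu)}\ll\ell e^{-\delta/\lambda_\ell}+\sum_{j\ge\ell}j2^{-K_j}e^{-\delta/\lambda_j}+T^{-\kappa/2}\qquad(\alpha\le\delta\le\tfrac52). \tag{5.3}$$

### Step 2. A good set

Let $\Omega=\{s:\delta\ge0,\ |y|\le20\alpha\}$ and $\mathcal B=\Omega\cap\{\delta\le20\alpha\}$. Let $\mathcal T_\ell$ be the set of $t$ satisfying the following conditions.

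- **(G1)** $|P_j|\le K_j/10$ and $|P_j'|\le K_j/\lambda_j$ on $\Omega$, for all $j\ge\ell$.
- **(G2)** $|\zeta(\sigma+it)M(\sigma)-1|\le\frac12$ for all $\sigma\ge\frac12+2\alpha$.
- **(G3)** $\alpha^{-2}\iint_{\mathcal B}|\zeta(s+it)M(s)|^{1/2}\,d\delta\,dy\le e^{\ell^2}$.

We claim that
$$\mu(\mathcal T_\ell^c)\ll e^{-\ell^2/2}. \tag{5.4}$$

Suppose (G1) fails for some $j$. By Cauchy's estimate, $|P_j|>K_j/10$ at a point within $\lambda_j$ of $\Omega$. By subharmonicity,
$$\lambda_j^{-2}\iint_{\delta\ge-2\lambda_j,\ |y|\le20\alpha+2\lambda_j}|P_j(s)|^{2K_j}\,d\delta\,dy\gg(K_j/10)^{2K_j}.$$
In this region $P_j(s)$ is a block sum of size $e^2\min(1,e^{-\delta/\lambda_{j+1}})$. By Corollary 5(b) and Markov's inequality, the event has $\mu$-measure $\ll(1+\alpha/\lambda_j)(C/K_j)^{K_j}$. Since $\alpha/\lambda_j\le e^j$, the sum over $j\ge\ell$ is $O(e^{-\ell^2})$.

For $\sigma\ge2$, the inequality in (G2) always holds, by (5.1) and $\zeta(\sigma+it)F(\sigma)=1+o(1)$. If it fails at some $\sigma\le2$, subharmonicity gives
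$$\alpha^{-2}\iint_{\alpha\le\delta\le5/2,\ |y|\le\alpha}|\zeta(s+it)M(s)-1|^2\,d\delta\,dy\gg1 .$$
By (5.3) and Minkowski's inequality in $\delta$, this event has $\mu$-measure
$$\ll\alpha^{-1}\Big(\ell\lambda_\ell^{1/2}e^{-e^\ell}+\sum_{j\ge\ell}j2^{-K_j}\lambda_j^{1/2}+T^{-\kappa/2}\Big)^2\ll e^{-\ell^2}.$$
Here we used $\lambda_j/\alpha\le e^j$ and $\ell\le\log\mathcal L$.

Finally, (5.2) and Hölder's inequality give $\int|\zeta M|^{1/2}d\mu\ll\ell^{1/2}(1+\lambda_\ell/\delta)^{1/2}$. The average of this over $\mathcal B$ is $O(\ell^{1/2})$. So (G3) fails with measure $O(\ell^{1/2}e^{-\ell^2})$. This proves (5.4).

### Step 3. A pointwise bound on the good set

Let $t\in\mathcal T_\ell$ not be an ordinate, and put $s_0=\frac12+2\alpha$. On $\Omega$, condition (G1) and (5.1) give $|M/F-1|\le\frac14$. Also, on $\Omega$,
$$\frac{F'}F=-\sum_{j\ge\ell}P_j'+O\Big(\sum_{p\le X}\frac{\log p}p\Big)\ll\mathcal L. \tag{5.5}$$
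On the whole half-line $\sigma\ge s_0$, both $\zeta M$ and $M/F$ lie within $\frac12$ of $1$. So the branches continued from $+\infty$ satisfy
$$\log\zeta(s_0+it)+\log F(s_0)=O(1). \tag{5.6}$$

Put $f(s)=\zeta(s+it)/\zeta(s_0+it)$. By (5.5) and (5.6), $|f|\le e^{O(\alpha\mathcal L)}|\zeta M|$ on $\mathcal B$. The functional equation gives $|f(\frac12-\delta+iy)|\ll T^\delta|f(\frac12+\delta+iy)|$ there. Thus (G3) bounds the mean of $|f|^{1/2}$ over the square $|\delta|,|y|\le20\alpha$ by $\exp(O(e^{2\ell}))$. By subharmonicity,
$$|f(s)|\le\exp(O(e^{2\ell}))\qquad(|s-s_0|\le16\alpha).$$

We now use Landau's argument. Since $f(s_0)=1$, Jensen's formula shows that $f$ has $O(e^{2\ell})$ zeros $z$ with $|z-s_0|\le8\alpha$. Write
$$f(s)=f_1(s)\prod_z\frac{s-z}{24\alpha}.$$
On $|s-s_0|=16\alpha$ each factor of the product has modulus at least $\frac13$. So $|f_1|\le\exp(O(e^{2\ell}))$ in that disc, while $|f_1(s_0)|\ge1$. Since $f_1$ has no zeros in $|s-s_0|\le8\alpha$, the Borel–Carathéodory theorem gives
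$$\log f_1(s)-\log f_1(s_0)\ll e^{2\ell},\qquad \log|f_1(s)|\ll e^{2\ell}\qquad(|s-s_0|\le4\alpha).$$

Along the segment from $s_0$ to $\frac12$, each linear factor changes argument by at most $\pi$. So $\arg f$ changes by $O(e^{2\ell})$. For $0\le y\le1/\mathcal L$,
$$\big|\log|f(\tfrac12+iy)|\big|\ll e^{2\ell}+\sum_z\log\frac{24\alpha}{|\frac12+iy-z|}.$$
Each summand has $L^8$ norm $\ll1+\log(\alpha\mathcal L)\ll\ell$ with respect to $\mathcal L\,dy$ on $[0,1/\mathcal L]$.

Define the following functions of $t$, which do not depend on $\ell$:
$$\Gamma(t)=1+\sum_j\Big(e^{-j}|P_j(\tfrac12)|+\Big|\sum_{p\in I_j}\frac{\omega_p^2}p\Big|\Big),\qquad\Gamma^*(t)=\Gamma(t)^8+\mathcal L\int_0^{1/\mathcal L}\Gamma(t+y)^8dy,$$
$$D(t)=|\operatorname{Im}\mathcal E(t)|^8+\mathcal L\int_0^{1/\mathcal L}|\operatorname{Re}\mathcal E(t+y)|^8dy .$$
Expanding the logarithms gives $P(t+y)+\log F(\frac12+iy)\ll e^\ell\,\Gamma(t+y)$. With (5.5) and (5.6), it follows that for $0\le y\le1/\mathcal L$,
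$$\mathcal E(t+y)=L(t+y)-\log\zeta(s_0+it)+O\big(e^{2\ell}\Gamma(t+y)\big).$$
Our bounds for $\arg f$ and $\log|f|$ now give
$$D(t)\ll e^{24\ell}\,\Gamma^*(t)\qquad\text{for almost all }t\in\mathcal T_\ell. \tag{5.7}$$

### Step 4. Summation over the scales

The sum $\sum_{p\in I_j}\omega_p^2/p$ is a block sum of size $\exp(-1/(2\lambda_{j+1}))$, and these sizes have bounded sum over $j\le J$. So Corollary 5(b) with $q=16$ gives $\|\Gamma^*\|_{L^2(\mu)}\ll1$.

We also need a trivial bound. By [Ti, Theorem 9.6(B)],
$$L(t)=\sum_{|t-\gamma|\le1}\log(\tfrac12+it-\rho)+O(\mathcal L), \tag{5.8}$$
where the sum is over $O(\mathcal L)$ zeros $\rho$ with ordinate $\gamma$. Together with $|P|\ll\mathcal L\Gamma$, this gives $D\ll\mathcal L^{16}\Gamma^*$ for almost all $t$.

Classify $t$ by the least $\ell$ with $t\in\mathcal T_\ell$, and use the trivial bound if there is none. By (5.4), (5.7) and Cauchy–Schwarz,
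$$\int D\,d\mu\ll\sum_\ell e^{24\ell-(\ell-1)^2/4}+\mathcal L^{16}e^{-\ell_1^2/4}\ll1. \tag{5.9}$$
This proves the proposition for $\operatorname{Im}\mathcal E$ and $h=0$.

By (5.8) and $|P|\le T^\kappa$, moving the endpoints of $[T,T+H]$ by at most $1$ changes $\int|\mathcal E|^4d\mu$ by $O(1)$. So for $0\le y\le1/\mathcal L$,
$$\int|\operatorname{Re}\mathcal E|^4d\mu\le\int|\operatorname{Re}\mathcal E(t+y)|^4\big(1+|U(t+y)-U(t)|\big)^4d\mu+O(1).$$
The difference $U_j(t+y)-U_j(t)$ is a block sum of size $e^{-j}$, or its real part. So $U(t+y)-U(t)$ is bounded in $L^8(\mu)$. Averaging over $y$ and using Cauchy–Schwarz and (5.9) proves the case $h=0$.

The general case follows by translating $t$, since $U(t-h)$ is again admissible. ∎

## 6. Proof of Theorem 2

Put $\mathbf U=(\operatorname{Re}e^{-i\phi_k}P(t+h_k))_{k\le d}$. In each part of the theorem we have a function $\Phi$ and a weight $\varpi$ such that
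$$|\Phi(x+z)-\Phi(x)|\ll(1+|z|)^4\varpi(x)\qquad(x,z\in\mathbb R^d). \tag{6.1}$$

- In (i), $\Phi$ is the indicator of an orthant with corner $a$. Take $\varpi(x)=\sum_kw(x_k-a_k)$, $n=1$ and $N=d$.
- In (ii), take $d=2$, $h_1=h_2=0$, $\phi_1=0$, $\phi_2=\pi/2$ and $\Phi=\mathbf 1_R$. Take $n=2$ and $\varpi(x)=\sum_{i\le N}w(x-a_i)$, where the $a_i$ are the centres of the discs.
- In (iii), take $\varpi=1$, $n=0$ and $N=1$.

In the first two cases (6.1) holds because, if $\Phi(x+z)\ne\Phi(x)$, the segment from $x$ to $x+z$ meets the boundary.

In every case $\varpi(\mathbf U)$ is a sum of $N$ terms $w(U-a)$ with $U$ admissible. We may subtract a constant so that $\Phi(0)=0$. Write $\approx$ for equality up to $O(NV^{-n/2})$.

**From $\zeta$ to primes.** By (6.1) and Proposition 6,
$$\mathbb E_T\Phi(Y)\approx\mathbb E_T\Phi(\mathbf U).$$

**From primes to the model.** Let $f=\psi_d*\Phi$. For $\beta\ne0$ we have $\int\partial^\beta\psi_d=0$. So (2.2) and (6.1) give
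$$|f-\Phi|\ll\varpi,\qquad|\partial^\beta f|\ll\varpi\quad\text{uniformly in }\beta\ne0.$$
Apply Lemma 3 to the block components of $\mathbf U$. It gives a short $A$ with
$$|A-f(\mathbf U)|+|A-\Phi(\mathbf U)|\ll\varpi(\mathbf U)\Theta .$$
By (4.2) and Corollary 5(a), the right side has mean $O(NV^{-n/2})$ under both $\mathbb E_T$ and $\mathbb E$. Also $\mathbb E|A|\ll NV^2$, because $|\Phi(x)|\ll N(1+|x|)^4$. Lemma 2(a) now gives
$$\mathbb E_T\Phi(\mathbf U)\approx\mathbb E_TA\approx\mathbb EA\approx\mathbb Ef(\mathbf U).$$

**From the model to Gaussians.** Following Lindeberg, replace $\omega_p$ by $\xi_p$ one prime at a time. The two variables have the same moments of order at most two. The third-order Taylor remainder of $f(x+z)$ is $O(|z|^3(1+|z|)^4\varpi(x))$. By Lemma 1(a), the step at $p$ therefore costs $O(p^{-3/2}NV^{-n/2})$.

Let $G'$ be the part of $G$ with $p\le X$. Summing over $p$ and using Lemma 1(a) again,
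$$\mathbb Ef(\mathbf U)\approx\mathbb Ef(G')\approx\mathbb E\Phi(G').$$
Finally, $G-G'$ is a Gaussian vector of bounded variance, independent of $G'$. So (6.1) and Lemma 1(a) give $\mathbb E\Phi(G')\approx\mathbb E\Phi(G)$. ∎

## 7. Proof of Theorem 1

Let $N(t)$ count the zeros with ordinate in $(0,t]$, and put $u(t)=\vartheta(t)/\pi+1$. Then $S=N-u$, and $u'=\mathcal L/2\pi+O(1)$ in our range. So $S$ decreases strictly between ordinates and jumps up at them. It falls by less than $1$ over any distance at most $1/\mathcal L$.

For fixed $b\ge1$, let $G_1=\operatorname{Im}\mathcal G(0)$ and $G_2=\operatorname{Im}\mathcal G(b/\mathcal L)$. The Gaussians $\Sigma=(G_1+G_2)/2$ and $\Delta=(G_2-G_1)/2$ are independent. By Mertens' theorem and partial summation, as $T\to\infty$,
$$\operatorname{Var}\Delta=\frac14\sum_{p\le T}\frac{1-\cos(b\log p/\mathcal L)}p\longrightarrow\frac14\int_0^b\frac{1-\cos x}x\,dx=\frac14\log b+O(1),$$
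and $\operatorname{Var}\Sigma\sim V$. Taking the difference of two cases of Theorem 2(i), we get
$$\mathbb P_T\big(S(t)\le a-c,\ S(t+b/\mathcal L)>a+c\big)=\mathbb P\big(|\Sigma-\pi a|<\Delta-\pi c\big)+O(V^{-1/2}). \tag{7.1}$$
The implied constant is independent of $a$, $c$ and, crucially, $b$.

**Lower bound in (i).** Take $c=1$ and $|a|\le A\sqrt V$. As $T\to\infty$, the Gaussian probability in (7.1) is at least
$$(1+o(1))\sqrt{2/\pi}\;e^{-\pi^2A^2/2}\,\mathbb E(\Delta-\pi)_+\,V^{-1/2}.$$
The limiting value of $\mathbb E(\Delta-\pi)_+$ tends to infinity with $b$. So we may fix $b=b(A,\varepsilon)$ such that the left side of (7.1) is at least $V^{-1/2}$ for all large $T$.

Thus $S-a$ changes sign in $[t,t+b/\mathcal L]$ for a set of $t$ of measure at least $H/\sqrt V$. A greedy selection gives $\gg H\mathcal L/(b\sqrt V)$ disjoint such intervals in $[T,T+H]$.

**Upper bound in (i).** Call an ordinate $\gamma\in(T,T+H]$ an *up-crossing* if $S(\gamma-)<a\le S(\gamma)$. Let $C_a$ be the number of distinct up-crossings. Every passage of $S-a$ from negative to positive contains one, so $Z_a\le2C_a+1$.

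At an up-crossing, the integer $m=\lceil u(\gamma)+a\rceil$ satisfies $N(\gamma-)<m\le N(\gamma)$, so $\gamma=\gamma_m$. Hence an interval of length $1/\mathcal L$ contains at most two up-crossings.

If $\gamma$ is an up-crossing and $\gamma-1/\mathcal L<t<\gamma$, then $S(t)\le a+1$ and $S(t+1/\mathcal L)>a-1$. By (7.1) with $b=1$ and $c=-1$, the set of such $t$ has measure $O(H/\sqrt V)$, since $\Sigma$ has density $O(V^{-1/2})$. Therefore $C_a\ll H\mathcal L/\sqrt V$. Dyadic summation gives the statement about $Z(T)$.

**Part (ii).** For all but finitely many $a$, we have $Z_a=2\,\#\{t\in[T,T+H]:S(t)=a\}+O(1)$. Changing variables between consecutive ordinates gives
$$\int_{-B}^BZ_a\,da=2\int_T^{T+H}\mathbf 1_{|S(t)|\le B}\,u'(t)\,dt+O(B).$$
For $B\le V^{1/3}$, Theorem 2(i) gives $\mathbb P_T(|S|\le B)=2\pi B/\sqrt{2\pi V}+O(V^{-1/2})$. Since $2\pi V=\pi\log_2T$, the result follows.

**Part (iii).** We have $u(t_m)=m$, so $t_{m-1}<\gamma_m\le t_m$ means that $m=\lceil u(\gamma_m)\rceil$. In that case $N(\gamma_m-)\le m-1<u(\gamma_m)\le m\le N(\gamma_m)$, so $\gamma_m$ is an up-crossing of level $0$. Conversely, we saw that each up-crossing gives one such $m$. The count is therefore $C_0$, and $(Z_0-1)/2\le C_0\ll H\mathcal L/\sqrt V$. ∎

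**Sharpness of Theorem 2(i).** The event $\{S(t)>1,\ S(t+1/\mathcal L)\le0\}$ is empty. Its Gaussian counterpart is $\{|\Sigma-\pi/2|<-\Delta-\pi/2\}$ with $b=1$, which has probability $\gg V^{-1/2}$. So the error term cannot be improved for $d\ge2$.
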